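\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{defi}[equation]{Definition}

\def\CA{{\mathcal{A}}}
\def\CB{{\mathcal{B}}}
\def\CC{{\mathcal{C}}}
\def\CE{{\mathcal{E}}}
\def\CF{{\mathcal{F}}}
\def\CM{{\mathcal{M}}}
\def\CN{{\mathcal{N}}}
\def\CR{{\mathcal{R}}}
\def\fa{{\mathfrak a}}
\def\fg{{\mathfrak g}}
\def\fh{{\mathfrak h}}
\def\fl{{\mathfrak l}}
\def\fn{{\mathfrak n}}
\def\fp{{\mathfrak p}}
\def\fu{{\mathfrak u}}
\def\gl{{\mathfrak{gl}}}
\def\bG{{\mathbb G}}
\def\bZ{{\mathbb Z}}
\def\Uh{\widehat{U}}
\def\Proj{\operatorname{Proj}\nolimits}
\def\Spec{\operatorname{Spec}\nolimits}
\def\Sym{\operatorname{Sym}\nolimits}
\def\St{\operatorname{St}\nolimits}
\def\HHH{\operatorname{H}\nolimits}
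\def\Hom{\operatorname{Hom}\nolimits}
\def\End{\operatorname{End}\nolimits}
\def\Ext{\operatorname{Ext}\nolimits}
\def\Coker{\operatorname{Coker}\nolimits}
\def\Homul{\operatorname{\underline{Hom}}\nolimits}
\def\gr{\operatorname{gr}\nolimits}
\def\coh{\operatorname{coh}\nolimits}
\def\stmodg{\operatorname{{\bf stmod}}(kG)}
\def\Stmodg{\operatorname{{\bf StMod}}(kG)}
\def\Db{{\bf D}^{b}}
\def\Dsg{{\bf D}_{\rm sg}}
\def\hgs{\HHH^*(G,k)}
\def\hev{\HHH^{\rm ev}(G,k)}

\begin{document}

\title[Localized stable categories and hypersurfaces]
{Localized stable categories of finite group schemes are
singularity categories of hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be any finite group scheme over an algebraically closed field
$k$ of characteristic $p>0$. We show that $kG$ is the quotient of a
noetherian algebra of finite global dimension by a regular sequence on
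whose span $G$ acts linearly. From this we build a noncommutative
projective hypersurface whose singular locus is $\Proj\hgs$ and whose
singularity category is the stable category $\stmodg$. The Verdier
localization of $\stmodg$ at a closed subvariety $V$ is the singularity
category of the complement of $V$. The construction also gives a formula
for the idempotent module $\CF_V$ for all $G$ and $V$, and a short new
proof of the finite generation theorem of Friedlander and Suslin.
\end{abstract}
\maketitle

\section{Introduction}
Let $k$ be an algebraically closed field of characteristic $p>0$, and let
$G$ be a finite group or, more generally, a finite group scheme over $k$.
For a closed subset $V$ of $V_G(k)=\Proj\hgs$, let $\CC_V$ be the Verdier
quotient of $\stmodg$ by the modules supported in $V$. Morphisms in
$\CC_V$ are computed with Rickard's idempotent module $\CF_V$ \cite{R}.
Carlson \cite{Ctriv} wrote down $\CF_V$ when $G$ is an elementary abelian
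$p$-group and $V$ is a point. In \cite{Cend} he went on to study
$\End_{\CC_V}(k)$ for finite groups and finite sets $V$, by reducing to
elementary abelian subgroups, a step that is not available for group
schemes. He found that the morphism groups in $\CC_V$ are finitely
generated over this ring when $V$ is a hypersurface, and need not be when
$V$ is finite. This is how the cohomology of coherent sheaves behaves on
an open subset of a projective variety. One would like to know whether
$\CC_V$ really is built from coherent sheaves.

For elementary abelian groups it is. Their group algebras are complete
intersections, a fact exploited by Eisenbud \cite{Eis} and by Avramov and
Iyengar \cite{AI}. A theorem of Orlov \cite{Orl} then identifies $\stmodg$
with the singularity category of a projective hypersurface; see Burke and
Walker \cite{BW} and Benson \cite{Ben}. Negron and Pevtsova \cite{NP}
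developed hypersurface methods for Hopf algebras that are quotients of
algebras of finite global dimension by central regular sequences.
Restricted enveloping algebras have this form, but group algebras in
general do not. A central regular sequence makes cohomology finite over
operators of degree two, and this already fails for the quaternion group.
The second Frobenius kernel of $GL_n$ is listed in \cite{NP} as an algebra
that should not have such a presentation.

In this paper we show that the obstacle disappears if $G$ is allowed to act
on the span of the regular sequence. For every finite group scheme $G$
there is a noetherian algebra $\Lambda$ of finite global dimension, free
over a power series ring $k[[z_1,\dots,z_n]]$ on whose variables $G$ acts
linearly, such that $\Lambda/(z_1,\dots,z_n)$ is a full matrix algebra over
$kG$ (Theorem \ref{thm:regular}). The $z_i$ need not be central, but if
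$y_1,\dots,y_n$ are the dual variables, then $w=\sum y_iz_i$ is. The
equation $w=0$ defines a sheaf $\CB$ of noetherian algebras on the
projective variety $\Proj R$, where $R=k[y_1,\dots,y_n]^G$. Our main result
is Theorem \ref{thm:main}. It says that the singular locus of $\CB$ is
homeomorphic to $V_G(k)$, and that for every closed $V\subseteq V_G(k)$
there is an equivalence of triangulated categories
\[
\CC_V \ \simeq\ \Dsg(\Proj R\setminus V,\ \CB).
\]
The right side is the bounded derived category of coherent $\CB$-modules on
the complement of $V$, modulo perfect complexes. For $V=\emptyset$ this is
Orlov's theorem for $\stmodg$, with no hypothesis on $G$.

The construction rests on one observation. Embed $G$ in $GL(E)$ by the
regular representation $E$. The Steinberg module of $GL(E)$ is projective
over the restricted enveloping algebra of $\gl(E)$, and it is also
projective over $kG$. The first fact splits a block $\CA$ off the completed
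enveloping algebra. The second makes the Chevalley--Eilenberg resolution
projective over the smash product $\Lambda=\CA\#kG$. It follows that the
trivial module has an injective resolution that is free of finite rank over
$k[y_1,\dots,y_n]$. The theorem of Friedlander and Suslin \cite{FS} is an
immediate consequence. Unlike the constructions of universal classes in
\cite{FS} and \cite{Tou}, this argument uses no functor cohomology. The
model is large, since $n=(\dim kG)^2$, and we make no attempt to reduce it.

Several ingredients are borrowed. That the enveloping algebra is Azumaya at
the Steinberg character goes back to Brown and Gordon \cite{BrG} and to
Bezrukavnikov, Mirkovi\'c and Rumynin \cite{BMR}. Equivariant modules over
such completions occur in the theory of modular Harish-Chandra bimodules
(see \cite{Los}). The complexes of Section \ref{sec:resol} are equivariant
forms of those of Shamash \cite{Sha}, Gulliksen \cite{Gul}, Eisenbud
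\cite{Eis}, and Avramov and Buchweitz \cite{AB}; see \cite{BG, NP} for
noncommutative algebras. Theorem \ref{thm:derived} is modeled on the graded
form of Orlov's theorem in \cite{BS}.

Section \ref{sec:back} fixes notation and recalls two known results. The
algebra $\Lambda$ is constructed in Section \ref{sec:block} and the
resolution of the trivial module in Section \ref{sec:resol}. In Section
\ref{sec:variety} we prove that $V_G(k)$ embeds in $\Proj R$, which is what
allows us to treat every $V$. The main theorem is proved in Section
\ref{sec:hyper}. Section \ref{sec:idem} gives the formula for $\CF_V$, and
the last section contains examples.

\section{Background} \label{sec:back}
Throughout, $G$ is a nontrivial finite group scheme over $k$. Its group
algebra $kG$ is a finite dimensional cocommutative Hopf algebra, with counit
$\varepsilon$ and augmentation ideal $I_G$. Unadorned tensor products are
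over $k$, and $G$ acts on them diagonally. We write $\Db(kG)$ for the bounded
derived category of finitely generated modules. Its quotient by the perfect
complexes is $\stmodg$ \cite{Buch}. For $V\subseteq V_G(k)$ closed, $\CM_V$
is the subcategory of $\stmodg$ consisting of the modules $M$ with
$V_G(M)\subseteq V$, and $\CC_V=\stmodg/\CM_V$. Our reference for group
schemes is \cite{Jan}.

If $G$ acts on an algebra $C$, an equivariant $C$-module is the same as a
module over the smash product $C\#kG$. For such a module $X$ and a
$kG$-module $M$, the product $X\otimes M$ is again equivariant. The module
$C\otimes M\cong (C\#kG)\otimes_{kG}M$ is projective over $C\#kG$ if $M$ is
projective over $kG$. Hence, $X\otimes M$ is projective whenever $X$ is.

If $G$ acts linearly on a polynomial ring $S$, then $S^G$ is a finitely
generated algebra, $S$ is finite over it, and the closed points of
$\Spec S^G$ are the $G(k)$-orbits of closed points of $\Spec S$
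\cite[\S12]{Mum}.

Suppose that $b\in kG$ and $b^p=0$. The even cohomology of $k[t]/(t^p)$ is
the polynomial ring on the periodicity class $\eta$ of degree two.
Restricting along $t\mapsto b$ and setting $\eta=1$ gives an algebra
homomorphism
\[
x_b:\hev\to k.
\]
We call $b$ a \emph{shifted element} if $b\in I_H\setminus I_H^2$ for some
subgroup scheme $H\cong\bG_{a(s)}\times(\bZ/p)^r$ of $G$. The following
theorem of Friedlander and Pevtsova builds on \cite{Crank} and \cite{SFB}.
We first use it in Theorem \ref{thm:embed}.

\begin{thm} \label{thm:fp} \cite{FP1, FP2}
For a shifted element $b\in I_H\setminus I_H^2$, the homomorphism $x_b$
determines a closed point $[b]$ of $V_G(k)$, which depends only on the class
of $b$ modulo $I_H^2$. Every closed point has this form. For $M$ finitely
generated, $[b]\in V_G(M)$ if and only if $M$ is not free over
$k[b]\cong k[t]/(t^p)$.
\end{thm}

Next, let $A$ be a graded noetherian ring of finite global dimension, let
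$w$ be a central non-zero-divisor of degree one, and let $B=A/wA$. Write
$\gr B$ for the category of finitely generated graded modules, and $\Dsg(B)$
for the quotient of $\Db(\gr B)$ by the perfect complexes. A \emph{matrix
factorization} $Q$ is a sequence of maps $\partial:Q_i\to Q_{i-1}$,
$i\in\bZ$, of projective objects of $\gr A$, such that $Q_{i-2}=Q_i(1)$
compatibly with $\partial$, and $\partial^2=w$. Let $\Coker Q$ be the
cokernel of $Q_1\to Q_0$. The complex $Q/wQ$ is a complete resolution of
this $B$-module.

\begin{prop} \label{prop:mf} \cite{Eis, Buch}
\begin{enumerate}
\item Every object $N$ of $\Dsg(B)$ is isomorphic to some $\Coker Q$, and
$N(1)\cong N[2]$.
\item If $Q/wQ$ is a complete resolution of $N\in\gr B$, then for
$N'\in\gr B$,
\[
\Hom_{\Dsg(B)}(N,N'[i])\cong\HHH^i\Hom_{\gr A}(Q,N').
\]
\item Let $f\in A$ be central and homogeneous. A complex $N$ becomes perfect
on inverting $f$ if and only if multiplication by some power of $f$ is zero
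on $N$ in $\Dsg(B)$.
\end{enumerate}
\end{prop}

Commutativity plays no role here (compare \cite{Chen}). The ring $B$ has
finite injective dimension on both sides, so Buchweitz's theory applies and
gives (2). A high syzygy over $B$ has projective dimension at most one over
$A$, which gives (1). For (3), the module $(\Coker Q)[f^{-1}]$ has a
complete resolution by $(Q/wQ)[f^{-1}]$, so it is perfect only if it is
projective. That happens exactly when multiplication by a power of $f$ on
$\Coker Q$ factors through a projective module.

\section{The Steinberg block} \label{sec:block}
Let $M$ be a vector space of dimension $m$. The Steinberg module $\St(M)$ is
the simple $GL(M)$-module with highest weight
\[
\lambda=(p-1)(m-1,m-2,\dots,1,0).
\]
Its character is the Schur function $s_\lambda$, and its dimension is
$p^{m(m-1)/2}$. It is simple and projective over the restricted enveloping
algebra $u(\gl(M))$ \cite[II.3.18, II.10.2]{Jan}.

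\begin{lemma} \label{lem:stproj}
If $M$ is a projective $kG$-module of finite dimension $m\geq2$, then
$\St(M)$ is a projective $kG$-module.
\end{lemma}

\begin{proof}
The $\beta$-numbers $\lambda_i+m-i$ of $\lambda$ are $0,p,\dots,(m-1)p$.
Every hook length is the difference between a $\beta$-number and a smaller
nonnegative integer that is not a $\beta$-number. So the product $h$ of the
hook lengths is prime to $p$. The Young symmetrizer $c$ of $\lambda$
satisfies $c^2=hc$, and $c/h$ is an idempotent with coefficients in
$\bZ_{(p)}$. Its image on $M^{\otimes|\lambda|}$ has the same character as in
characteristic zero, namely $s_\lambda$. Hence, the image is $\St(M)$. As
$|\lambda|\geq1$, the module $M^{\otimes|\lambda|}$ is projective, and so is
this direct summand.
\end{proof}

Let $\fh$ be a finite dimensional restricted Lie algebra on which $G$ acts.
The map $\xi(v)=v^p-v^{[p]}$ is a $p$-semilinear bijection from $\fh$ onto a
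$G$-stable subspace $P=P_\fh$ of the center of $U(\fh)$. The algebra
$U(\fh)$ is free of finite rank over $\Sym(P)$, and
$U(\fh)/PU(\fh)=u(\fh)$. Choose a basis $z_1,\dots,z_n$ of $P$, with dual
basis $y_1,\dots,y_n$. Set
\[
Z=k[[z_1,\dots,z_n]],\qquad \Uh=Z\otimes_{\Sym(P)}U(\fh),\qquad
S=\Sym(P^*)=k[y_1,\dots,y_n].
\]
The group scheme $G$ acts on all three algebras. We add a subscript $\fh$
when it is needed.

Now let $E=kG$ be the regular module, and let
\[
\fg=\gl(E),\qquad W=\St(E).
\]
For the rest of the section $\fh=\fg$. Because $W$ is simple, projective and
injective, $\End_k(W)$ is a block of $u(\fg)$. Lift its identity element to
an idempotent $\beta$ of $\Uh$. By Nakayama's Lemma, $\beta\Uh(1-\beta)$ and
$(1-\beta)\Uh\beta$ are zero. So $\beta$ is central and is the only lift.
Therefore it is fixed by the $k$-points of $GL(E)$. That group is reduced
and acts rationally on each $\Uh/P^j\Uh$, so $\beta$ is $G$-invariant.
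Define
\[
\CA=\Uh\beta,\qquad \Lambda=\CA\#kG.
\]
Then $\CA$ is free of finite rank over $Z$, and $\CA/P\CA=\End_k(W)$.

Fix a homogeneous system of parameters $t_1,\dots,t_n$ of $\Sym(P)^G$. The
ring $k[[t_1,\dots,t_n]]$ is central in $\Lambda$, and $\Lambda$ is a finite
module over it.

\begin{thm} \label{thm:regular}
The algebra $\Lambda$ is noetherian and has global dimension at most $n$. It
is free as a left $Z$-module, $P\Lambda$ is a two-sided ideal, and
\[
\Lambda/P\Lambda\ \cong\ \End_k(W)\otimes kG.
\]
The $\Lambda/P\Lambda$-modules are the modules $W\otimes M$, for $M$ a
$kG$-module.
\end{thm}

\begin{proof}
Since $P$ is $G$-stable, $P\Lambda$ is an ideal, with quotient
$\End_k(W)\#kG$. The action of $G$ on $\End_k(W)$ comes from its action on
$W$. This gives the description of the quotient and of its modules. Only the
global dimension remains.

The Chevalley--Eilenberg resolution of $W$ has terms
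$U(\fg)\otimes\bigwedge^i\fg\otimes W$, $0\leq i\leq n$, with $U(\fg)$
acting on the first factor. It is equivariant for $GL(E)$. The algebra $\CA$
is flat over $U(\fg)$, and $\CA\otimes_{U(\fg)}W=W$. So we have an exact
sequence of $\Lambda$-modules
\[
0\to\CA\otimes{\textstyle\bigwedge^n}\fg\otimes W\to\dots\to
\CA\otimes\fg\otimes W\to\CA\otimes W\to W\to0.
\]
By Lemma \ref{lem:stproj}, each $\bigwedge^i\fg\otimes W$ is projective over
$kG$. Hence, this is a projective $\Lambda$-resolution. Tensoring with $M$
shows that every $W\otimes M$ has projective dimension at most $n$.

A simple $\Lambda$-module is annihilated by $t_1,\dots,t_n$, hence by a
power of $P$, and hence by $P$. So it has the form $W\otimes M$. For an
algebra that is finite over a central noetherian local ring, the global
dimension is the largest projective dimension of a simple module.
\end{proof}

If $\epsilon\in\CA$ is an idempotent that lifts one of rank one in
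$\End_k(W)$, then $\epsilon\Lambda\epsilon$ is Morita equivalent to
$\Lambda$. It is free over $Z$, and its quotient by $z_1,\dots,z_n$ is $kG$
itself.

\section{A resolution of the trivial module} \label{sec:resol}
We make the next construction for more Lie algebras than $\fg$, because
Section \ref{sec:variety} depends on comparing them.

\begin{defi} \label{def:triple}
A triple $\tau=(\fh,X,Y)$ consists of a restricted Lie algebra with an action
of $G$ and two equivariant $u(\fh)$-modules, all finite dimensional, such that
$Y$ is injective over $u(\fh)$ and $\Hom_\fh(X,Y)$ is the trivial
$kG$-module $k$. A morphism $\tau\to\tau'$ consists of an equivariant
restricted homomorphism $\iota:\fh\to\fh'$ and equivariant $\fh$-linear maps
$X\to X'$ and $Y'\to Y$ that induce an isomorphism
$\Hom_{\fh'}(X',Y')\to\Hom_\fh(X,Y)$.
\end{defi}

A finite dimensional $kG$-module $M$ gives the triple
\[
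\tau_M=(\gl(M),\St(M),\St(M)).
\]

Fix a triple $\tau$. Let $K=\Uh\otimes\bigwedge P$ be the Koszul complex,
with exterior generators $e_1,\dots,e_n$ and $de_i=z_i$. It is a dg algebra
with an action of $G$, and $X$ is a module over it through $K\to u(\fh)$. By
a \emph{$K$-resolution} of $X$ we mean an equivariant dg $K$-module $F$ that
is, over $\Uh$, a resolution of $X$ by finitely generated projective modules,
with equivariant augmentation. One example is a semifree resolution of $X$
over $K\#kG$ with finitely many generators in each degree. Given $F$, set
\[
J=\Hom_{\Uh}(F,Y)\otimes S,\qquad
\delta(\phi\otimes f)=\phi d\otimes f+\sum_i\phi e_i\otimes y_if,
\]
with $\Hom_{\Uh}(F_i,Y)\otimes S_j$ in degree $i+2j$. We have $\delta^2=0$,
because $de_i+e_id=z_i$ annihilates $Y$ and the $e_i$ generate an exterior
algebra. The map $\delta$ is $S$-linear. It is also $G$-linear, because
$\sum z_i\otimes y_i$ is invariant.

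\begin{lemma} \label{lem:resol}
The complex $J$ is a resolution of the trivial $kG$-module.
\end{lemma}

\begin{proof}
Let $S^\vee$ be the graded dual of $S$, and let $T(F)=(F/PF)\otimes S^\vee$
with differential $d\otimes1+\sum e_i\otimes y_i$. Then
$J=\Hom_{u(\fh)}(T(F),Y)$. As $Y$ is injective, it suffices to show that
$T(F)\to X$ is a quasi-isomorphism.

For this we need only the action of $K_0=Z\otimes\bigwedge P$. A $k$-linear
section of $F_0\to X$ extends to a $K_0$-linear quasi-isomorphism
$K_0\otimes X\to F$. Both complexes are free resolutions over $Z$, so the map
remains a quasi-isomorphism modulo $P$. Filtering by the degree in $S^\vee$,
we see that $T(K_0)\otimes X\to T(F)$ is a quasi-isomorphism. Finally,
$T(K_0)=\bigwedge P\otimes S^\vee$ is the graded dual of the Koszul
resolution of $k$ over $S$.
\end{proof}

Multiplication by an invariant $f\in S_j^G$ is a chain map $J\to J[2j]$ of
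$kG$-modules. By the lemma it is a morphism $k\to k[2j]$ in the derived
category. Thus, we get a ring homomorphism
\[
\theta_\tau:S^G\to\hev.
\]
More generally, for a list of triples $\tau_1,\dots,\tau_s$, the resolution
$J_1\otimes\dots\otimes J_s$ defines a homomorphism
\[
\theta_{\tau_1,\dots,\tau_s}:
(S_{\fh_1}\otimes\dots\otimes S_{\fh_s})^G\to\hev.
\]

\begin{lemma} \label{lem:compare}
These homomorphisms do not depend on the choice of the $K$-resolutions. For a
morphism $\tau\to\tau'$ we have $\theta_{\tau'}=\theta_\tau\iota^*$, where
$\iota^*:S_{\fh'}\to S_\fh$ is induced by $\iota$. The same holds for a
morphism applied to one member of a list.
\end{lemma}

\begin{proof}
Let $F$ be a semifree resolution of $X$ over $K\#kG$, and let $F'$ be any
$K'$-resolution of $X'$. The map $\iota$ induces $K\to K'$, and $X\to X'$
lifts to a map $F\to F'$ of dg $K\#kG$-modules. Together with $Y'\to Y$ and
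$\iota^*$, it gives an equivariant $S_{\fh'}$-linear chain map $J'\to J$.
This is an isomorphism on $\HHH^0$ by Definition \ref{def:triple}. So it is a
quasi-isomorphism, and it remains one after tensoring with other complexes.
The formula follows. The identity morphism gives the independence.
\end{proof}

We return to $\tau_E=(\fg,W,W)$, and write
\[
R=S_\fg^G,\qquad \theta=\theta_{\tau_E}:R\to\hgs.
\]

\begin{thm} \label{thm:finite}
The module $W$ has a $K$-resolution $F$ of finite length whose terms are
projective $\Lambda$-modules. For this $F$, the complex $J$ is an injective
resolution of the $kG$-module $k$, and it is free of finite rank over $S$.
\end{thm}

\begin{proof}
Take a semifree resolution $F'$ of $W$ over $(\CA\otimes\bigwedge P)\#kG$
with finitely many generators in each degree. Its terms are projective over
$\Lambda$. Let $F$ be the quotient by the dg submodule $F'_{>n}+dF'_{n+1}$.
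Then $F_n$ is an $n$th syzygy of $W$, so it is projective by Theorem
\ref{thm:regular}. Each $\Hom_{\CA}(F_i,W)$ is finite dimensional, so $J$
has finite rank over $S$. For a finite dimensional $kG$-module $N$,
\[
\Hom_{kG}(N,\Hom_{\CA}(F_i,W)\otimes S_j)\cong
\Hom_\Lambda(F_i,W\otimes S_j\otimes N^*).
\]
This is exact in $N$, so the terms of $J$ are injective.
\end{proof}

\begin{cor}[Friedlander--Suslin] \label{cor:fs}
For finitely generated $kG$-modules $M$ and $N$, the module $\Ext^*_{kG}(M,N)$
is finitely generated over $R$, acting through $\theta$. In particular,
$\hgs$ is a finitely generated algebra.
\end{cor}

\begin{proof}
It is the cohomology of $(M^*\otimes J\otimes N)^G$. This is an
$R$-submodule of a finitely generated $S$-module, and $S$ is finite over the
noetherian ring $R$.
\end{proof}

\section{The map on varieties} \label{sec:variety}
By Corollary \ref{cor:fs}, $\theta$ induces a finite morphism
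$\theta^*:V_G(k)\to\Proj R$. The goal of this section is to prove that it is
injective.

We regard $f\in S_\fh$ as the function $v\mapsto f(\xi(v))$ on $\fh$. Let
$x:\hev\to k$ be an algebra homomorphism. For a list of triples, the
composition $x\theta_{\tau_1,\dots,\tau_s}$ is evaluation at a point
\[
(v_1,\dots,v_s)\in\fh_1\times\dots\times\fh_s,
\]
which is unique up to the diagonal action of $G(k)$. We call any such point a
\emph{position} of $x$ for the list.

\begin{lemma} \label{lem:position}
Let $(v_1,\dots,v_s)$ be a position of $x$ for $\tau_1,\dots,\tau_s$.
\begin{enumerate}
\item Deleting or permuting coordinates gives a position for the
corresponding list.
\item For a morphism $\tau_i\to\tau_i'$, replacing $v_i$ by $\iota(v_i)$
gives a position for the list with $\tau_i'$ in place of $\tau_i$.
\item If the triples are restricted along a homomorphism $\alpha:G\to G'$,
then $(v_1,\dots,v_s)$ is also a position of $x\alpha^*$.
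\item If $\tau_i=\tau_j$, then $v_i=v_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), use the quasi-isomorphisms $k\to J_i$ and the symmetry of the tensor
product. Statement (2) is Lemma \ref{lem:compare}. Statement (3) holds
because $K$-resolutions restrict to $K$-resolutions.

For (4), take a position for a list of more than $|G(k)|$ copies of
$\tau=\tau_i$. By (1), its coordinates lie in a single orbit, so two of them
are equal. By (1) again, the list $\tau,\tau$ has a position $(v,v)$. All of
its positions are conjugate to this one.
\end{proof}

\begin{prop} \label{prop:natural}
Let $(v_M,v_N)$ be a position of $x$ for $\tau_M,\tau_N$. Then
$\phi v_M=v_N\phi$ for every $kG$-homomorphism $\phi:M\to N$.
\end{prop}

\begin{proof}
Consider an exact sequence $0\to M'\to M\to M''\to0$ of $kG$-modules and a
position $(v,v',v'')$ for $\tau_M,\tau_{M'},\tau_{M''}$. We claim that $v$
preserves $M'$ and induces $v'$ and $v''$. The proposition follows from the
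claim on adding the kernel, image and cokernel of $\phi$ to the list. The
claim is invariant under $G(k)$, so we need to check it for only one
position.

Let $\fp\subseteq\gl(M)$ be the stabilizer of $M'$. Let $\fn$ be the kernel
of the projection from $\fp$ to $\fl=\gl(M')\oplus\gl(M'')$. Let $X$ be the
space of fixed points in $\St(M)$ of the unipotent radical of the stabilizer
of $M'$ in $GL(M)$. By Smith's theorem \cite[II.2.11]{Jan}, $X$ is the simple
$GL(M')\times GL(M'')$-module of highest weight $\lambda$. That is,
\[
X\cong\St(M')\otimes\St(M'')\otimes\chi,
\]
where $\chi$ is a power of the determinant of $M'$. The module $\St(M)$ is
injective over $u(\fp)$ and free over the local algebra $u(\fn)$. So
\[
\dim\St(M)^\fn=\dim\St(M)/p^{\dim\fn}=\dim X,
\]
and $\St(M)^\fn=X$. It follows that $\Hom_\fp(X,\St(M))=\End_\fl(X)$ is
spanned by the inclusion. Thus, $\pi=(\fp,X,\St(M))$ and $\sigma=(\fl,X,X)$
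are triples. The inclusion of $X$ and the maps $\fp\to\gl(M)$ and
$\fp\to\fl$ give morphisms $\pi\to\tau_M$ and $\pi\to\sigma$. By parts (4)
and (2) of Lemma \ref{lem:position}, the list $\tau_M,\sigma$ has a position
$(v,\bar v)$, where $v\in\fp$ and $\bar v$ is its image in $\fl$.

It remains to see that $\sigma$ can be replaced by $\tau_{M'},\tau_{M''}$.
Let $F'$ and $F''$ be $K$-resolutions of $\St(M')$ and $\St(M'')$. Over
their power series rings $Z'$ and $Z''$, they are homotopy equivalent to sums
of Koszul complexes. Hence,
\[
\bigl(Z_\fl\otimes_{Z'\otimes Z''}(F'\otimes F'')\bigr)\otimes\chi
\]
is a $K$-resolution of $X$. Here, twisting by $\chi$ does not change the
action of $P_\fl$, because $\chi$ is a restricted module. With this choice,
the complex $J$ for $\sigma$ is $J'\otimes J''$.
\end{proof}

\begin{cor} \label{cor:element}
Every position of $x$ for $\tau_E$ is left multiplication by an element
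$a=a(x)$ of $kG$, which is unique up to conjugation by $G(k)$. For every $M$,
the action of $a$ on $M$ is a position of $x$ for $\tau_M$. For a
homomorphism $\alpha:G\to G'$ we may take $a(x\alpha^*)=\alpha(a(x))$.
\end{cor}

\begin{proof}
Extend a position $v$ for $\tau_E$ to a position $(v,v_M)$ for
$\tau_E,\tau_M$, and set $a=v(1)$. For $u\in M$, apply Proposition
\ref{prop:natural} to the map $kG\to M$ with $1\mapsto u$. It gives
$v_M(u)=au$. When $M=E$, we have $v_M=v$ by Lemma \ref{lem:position}(4). For
the last statement take $M=kG'$ and use Lemma \ref{lem:position}(3).
\end{proof}

\begin{lemma} \label{lem:linear}
If $b\in kG$ and $b^p=0$, then $a(x_b)\equiv b$ modulo $I_G^2$.
\end{lemma}

\begin{proof}
Let $a=a(x_b)$. For the trivial module $k$, we can choose a $K$-resolution
on which $G$ acts trivially. So $\theta_{\tau_k}$ vanishes in positive
degrees, and $a\in I_G$.

Let $\ell$ be a linear form on $kG$ that vanishes on $1$ and on $I_G^2$. We
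must show that $\ell(a)=\ell(b)$. Let $M=k^2$, let $\nu\in\gl(M)$ be nonzero
with square zero, and let $c\in kG$ act on $M$ by $\varepsilon(c)+\ell(c)\nu$.
Then $G$ acts through the group of matrices $1+t\nu$. Let $\fu=k\nu$, so
that $u(\fu)=k[\nu]/(\nu^p)$. The module $\St(M)=\Sym^{p-1}(M)$ is free of
rank one over $u(\fu)$, and $1+t\nu$ acts on it by $\sum_{j<p}t^j\nu^j/j!$.
So $kG$ acts on it through an algebra homomorphism
\[
\varphi:kG\to u(\fu),\qquad
\varphi(c)\equiv\varepsilon(c)+\ell(c)\nu\pmod{\nu^2}.
\]
The fixed line of $\St(M)$ gives a morphism from the triple
$\rho=(\fu,k,\St(M))$ to $\tau_M$.

For $\rho$ we have $\Uh=k[[\nu]]$ and $z_1=\nu^p$. A $K$-resolution of $k$ is
$\nu:\Uh\to\Uh$, with $e_1$ acting by $\nu^{p-1}$ and $G$ acting trivially.
The complex $J$ is then
\[
\St(M)\xrightarrow{\ \nu\ }\St(M)\xrightarrow{\nu^{p-1}}\St(M)y_1
\xrightarrow{\ \nu\ }\St(M)y_1\to\cdots.
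\]
This is the periodic resolution of $k$ over $u(\fu)$, so
$\theta_\rho(y_1)=\varphi^*(\eta)$. Write $\varphi(b)=\nu g$, where $g$ has
constant term $\ell(b)$. The homomorphism $t\mapsto\nu g$ lifts to the
periodic projective resolutions by multiplication by $1$, $g$ and $g^p$ in
degrees $0$, $1$ and $2$. Hence, $x_b\theta_\rho(y_1)=\ell(b)^p$. This says
that $\ell(b)\nu$ is a position of $x_b$ for $\rho$, and therefore for
$\tau_M$. It is the only one, because $G(k)$ fixes $\nu$. By Corollary
\ref{cor:element}, it equals $\ell(a)\nu$.
\end{proof}

Let $\CR_G\subseteq kG$ be the set of all the elements $a(x)$ and their
conjugates. It is the inverse image in $\fg$ of the image of the finite map
$\Spec\hev\to\Spec R$. So it is a closed cone.

\begin{thm} \label{thm:embed}
The map $\theta^*:V_G(k)\to\Proj R$ is a homeomorphism onto a closed subset.
The closed points of the image are the $G(k)$-orbits of lines in $\CR_G$.
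Those of $\theta^*V_G(M)$ are given by the nonzero $a\in\CR_G$ such that $M$
is not free over $k[a]$.
\end{thm}

\begin{proof}
By Theorem \ref{thm:fp}, a closed point of $V_G(k)$ has the form $[b]$ with
$b\in I_H\setminus I_H^2$. By Corollary \ref{cor:element} and Lemma
\ref{lem:linear}, applied to $H$, we may take $a=a(x_b)$ to be an element of
$kH$ that is congruent to $b$ modulo $I_H^2$. So $a$ is a shifted element and
$[a]=[b]$. The point $\theta^*[b]$ determines $a$ up to conjugation and a
nonzero scalar, and neither of these changes $[a]$. Thus, $\theta^*$ is
injective on closed points. A finite morphism of schemes of finite type over
$k$ with this property is a homeomorphism onto a closed subset. The last
statement follows from Theorem \ref{thm:fp}, since $[a]=[b]$.
\end{proof}

From now on we identify $V_G(k)$ with its image in $\Proj R$.

\section{The hypersurface} \label{sec:hyper}
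In this section $P$, $Z$ and $S$ belong to $\fg$, and $F$ and $J$ are as in
Theorem \ref{thm:finite}. Define
\[
A=(S\otimes\CA)\#kG,\qquad w=\sum_iy_i\otimes z_i,\qquad B=A/wA.
\]
We grade $A$ by the degree in $S$, so that $A_0=\Lambda$. The element $w$ and
the ring $R$ are central in $A$, because they are invariant and are central
in $S\otimes\CA$.

\begin{lemma} \label{lem:A}
The ring $A$ is noetherian of finite global dimension, and $w$ is not a zero
divisor.
\end{lemma}

\begin{proof}
The ring $A$ is finite over the central subring
$R\otimes k[[t_1,\dots,t_n]]$, and it is free over the domain $S\otimes Z$,
which contains $w$. The functor $X\mapsto S\otimes X$ from $\Lambda$-modules
to $A$-modules is exact and left adjoint to restriction. So every
$S\otimes X$ has projective dimension at most $n$. Any $A$-module $N$ has a
Koszul resolution with terms $S\otimes(\bigwedge^iP^*\otimes N)$,
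$0\leq i\leq n$. Hence, its projective dimension is at most $2n$.
\end{proof}

For a $kG$-module $M$, let
\[
\Phi(M)=S\otimes W\otimes M.
\]
It is a graded $B$-module, since $P$ annihilates $W$. The functor is exact
and induces $\Phi:\Db(kG)\to\Dsg(B)$.

\begin{prop} \label{prop:ff}
The functor $\Phi:\Db(kG)\to\Dsg(B)$ is fully faithful. For a module $M$ and
a homogeneous $f\in R$, multiplication by $f$ on $\Phi(M)$ is zero in
$\Dsg(B)$ if and only if $\theta(f)$ annihilates $\Ext^*_{kG}(M,M)$.
\end{prop}

\begin{proof}
The complex $S\otimes F\otimes M$ is a finite projective $A$-resolution of
$\Phi(M)$. The operator $\sigma=\sum y_i\otimes e_i$ on it is $A$-linear,
with $d\sigma+\sigma d=w$ and $\sigma^2=0$. So
\[
Q_i=\bigoplus_{j\in\bZ}(S\otimes F_{i-2j}\otimes M)(-j),\qquad
\partial=d+\sigma,
\]
defines a matrix factorization. The summands with $j<0$ form a subcomplex of
$Q/wQ$ that vanishes in large degrees. The quotient is Shamash's projective
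$B$-resolution of $\Phi(M)$ \cite{Sha, Eis}; its exactness can be checked
over the commutative ring $S\otimes Z$. Hence, $Q/wQ$ is a complete
resolution of $\Phi(M)$.

For a second module $N$, the summands with $j<0$ have no nonzero maps to
$\Phi(N)$, and
\begin{align*}
\Hom_{\gr A}(Q_i,\Phi(N))
&=\bigoplus_{j\geq0}\Hom_\Lambda(F_{i-2j}\otimes M,\,S_j\otimes W\otimes N)\\
&=\Hom_{kG}(M,J^i\otimes N).
\end{align*}
The differential induced by $\partial$ is $\delta$. By Proposition
\ref{prop:mf}(2) and Theorem \ref{thm:finite}, the group
$\Hom_{\Dsg(B)}(\Phi(M),\Phi(N)[i])$ is zero for $i<0$. It is zero for $i>0$
if $N$ is injective. For $i=0$ it is identified by $\Phi$ with
$\Hom_{kG}(M,N)$. Dimension shifting in $N$ shows that $\Phi$ is bijective on
$\Ext^i_{kG}(M,N)$ for all $i$. As modules generate $\Db(kG)$, the functor is
fully faithful.

If $f$ has degree $j$, then
$\Hom_{\gr A}(Q_i,\Phi(M)(j))=\Hom_{\gr A}(Q_{i+2j},\Phi(M))$. Under this
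identification, the class of $f:\Phi(M)\to\Phi(M)(j)$ is $f$ times the class
of the identity in $\HHH^*\Hom_{kG}(M,J\otimes M)$. That is, it is the image
of $\theta(f)$ in $\Ext^{2j}_{kG}(M,M)$.
\end{proof}

\begin{lemma} \label{lem:nilp}
Each of $t_1,\dots,t_n$ acts nilpotently on every object of $\Dsg(B)$.
\end{lemma}

\begin{proof}
Let $Q$ be a matrix factorization and let $t$ be one of the $t_j$. The
quotient $\bar Q=Q/S_+Q$ is a complex. Its component in any one internal
degree is a bounded complex of projective $\Lambda$-modules.

As graded $S\otimes Z$-modules the $Q_i$ are projective, and hence free.
Write $\partial$ as a matrix, and let $\partial'$ be its derivative with
respect to $y_i$. From $\partial^2=w$ we get
$\partial\partial'+\partial'\partial=z_i$. The map $\partial'$ need not be
equivariant, but it does show that $P$ annihilates the homology of $\bar Q$.
So $\bar Q[t^{-1}]$ is acyclic.

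It follows that the component of $\bar Q[t^{-1}]$ in internal degree zero is
contractible over $\Lambda[t^{-1}]$. Extend a contraction periodically, and
lift it to a periodic $A[t^{-1}]$-linear map $h$ on $Q[t^{-1}]$. Then
$\partial h+h\partial$ commutes with $\partial$ and is the identity modulo
$S_+$. By the graded Nakayama Lemma it is an automorphism. Thus, $Q[t^{-1}]$
is contractible, and $(\Coker Q)[t^{-1}]$ is projective. Now apply parts (1)
and (3) of Proposition \ref{prop:mf}.
\end{proof}

\begin{thm} \label{thm:derived}
The functor $\Phi:\Db(kG)\to\Dsg(B)$ is an equivalence.
\end{thm}

\begin{proof}
Idempotents split in $\Db(kG)$. So by Proposition \ref{prop:ff}, the
essential image is a thick subcategory. By Proposition \ref{prop:mf}(1), it
is closed under twists.

If a power of $t_j$ is zero on an object, then the object is a direct summand
of the cone of that power. Apply this and Lemma \ref{lem:nilp} to
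$t_1,\dots,t_n$ in turn. We find that every object is a direct summand of a
Koszul complex whose homology is annihilated by powers of all the $t_j$, and
hence by a power of $P$. Filtering the homology by powers of the ideal $PB$,
we are reduced to modules over $B/PB=(S\otimes\End_k(W))\#kG$. These have the
form $W\otimes L$, where $L$ is a finitely generated equivariant graded
$S$-module.

If $L=(S\otimes M)(j)$ for a $kG$-module $M$, then $W\otimes L$ is in the
image. Hence, the same is true if $L$ has a finite equivariant resolution by
modules of this kind. A module concentrated in one degree has such a
resolution, namely the Koszul resolution. This takes care of
$L/L_{\geq r}$ for every $r$. For $r$ at least the regularity of $L$, the
$i$th syzygy of $L_{\geq r}$ over $S$ is generated in degree $r+i$. So its
free cover can be chosen equivariantly, as the tensor product of $S$ with
that homogeneous component. By Hilbert's Syzygy Theorem, the resulting
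resolution of $L_{\geq r}$ is finite.
\end{proof}

Let $\CB$ be the sheaf of algebras on $\Proj R$ whose sections on $D_+(f)$
are $B[f^{-1}]_0$. These algebras are noetherian. For an open set $U$, let
$\coh(U,\CB)$ be the category of quasi-coherent $\CB|_U$-modules that are
locally finitely generated. Call a complex perfect if it is perfect over
$B[f^{-1}]_0$ whenever $D_+(f)\subseteq U$. The singularity category
$\Dsg(U,\CB)$ is the quotient of $\Db(\coh(U,\CB))$ by the perfect complexes.
We say that $\CB$ is regular on $U$ if this quotient is zero.

\begin{thm} \label{thm:main}
Let $G$ be a finite group scheme, let $V$ be a closed subset of $V_G(k)$, and
let $U=\Proj R\setminus V$. Then $M\mapsto S\otimes W\otimes M$ induces an
equivalence of triangulated categories
\[
\CC_V\ \simeq\ \Dsg(U,\CB).
\]
In particular, $\stmodg\simeq\Dsg(\Proj R,\CB)$. The sheaf $\CB$ is regular
on an open set if and only if that set does not meet $V_G(k)$.
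\end{thm}

\begin{proof}
First let $U$ be any open set. Let $\fa\subseteq R_+$ be the ideal generated
by the homogeneous $f$ with $D_+(f)\subseteq U$. Since $B$ is generated in
degrees zero and one, each $B[f^{-1}]$ is strongly graded. So its graded
modules are equivalent to modules over $B[f^{-1}]_0$. As in Serre's theorem,
sheafification identifies $\coh(U,\CB)$ with the quotient of $\gr B$ by the
Serre subcategory of modules annihilated by a power of $\fa$. By
\cite[Theorem 3.2]{Miy}, $\Db(\coh(U,\CB))$ is the quotient of $\Db(\gr B)$
by the complexes with homology in that subcategory. Therefore,
\[
\Dsg(U,\CB)\simeq\Dsg(B)/\CN,
\]
where $\CN$ consists of the complexes that become perfect on inverting any
homogeneous $f\in\fa$.

Let $M$ be a $kG$-module. By Propositions \ref{prop:mf}(3) and \ref{prop:ff},
$\Phi(M)\in\CN$ if and only if, for every homogeneous $f\in\fa$, a power of
$\theta(f)$ annihilates $\Ext^*_{kG}(M,M)$. That is the condition
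$\theta^*V_G(M)\cap U=\emptyset$. So the thick subcategory $\Phi^{-1}(\CN)$
of $\Db(kG)$ contains the perfect complexes, and its image in $\stmodg$ is
$\CM_{V'}$, where $V'$ is the complement of $(\theta^*)^{-1}(U)$. Theorem
\ref{thm:derived} now gives $\CC_{V'}\simeq\Dsg(U,\CB)$.

If $U=\Proj R\setminus V$, then $V'=V$ by Theorem \ref{thm:embed}. The last
statement holds because $\CC_{V'}$ is zero exactly when $V'=V_G(k)$.
\end{proof}

\section{Idempotent modules} \label{sec:idem}
Recall that Rickard's triangle $\CE_V\to k\to\CF_V\to$ in $\Stmodg$ is
characterized by two properties \cite{R}. The module $\CE_V$ lies in the
localizing subcategory generated by $\CM_V$, and
$\Homul_{kG}(M,\CF_V)=0$ for all $M\in\CM_V$.

By Theorem \ref{thm:embed}, any closed $V\subseteq V_G(k)$ is the zero set in
$\Proj R$ of homogeneous invariants $f_1,\dots,f_s$ of positive degree. Let
$J$ be as in Theorem \ref{thm:finite}, and let $D$ be the total complex of
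the \v Cech complex
\[
\bigoplus_iJ[f_i^{-1}]\to\bigoplus_{i<j}J[(f_if_j)^{-1}]\to\dots\to
J[(f_1\cdots f_s)^{-1}],
\]
with the first term in \v Cech degree zero.

\begin{thm} \label{thm:idem}
The module $\CF_V$ is stably isomorphic to the module $Z^0(D)$ of cycles of
degree zero, and $k\to\CF_V$ is induced by $J\to D$. For finitely generated
$M$ and $N$ and all $i\in\bZ$,
\[
\Hom_{\CC_V}(M,\Omega^{-i}(N))\cong\HHH^i\Hom_{kG}(M,D\otimes N).
\]
\end{thm}

\begin{proof}
We work in the homotopy category of complexes of injective $kG$-modules. The
functor $Z^0$ identifies the subcategory of acyclic complexes with $\Stmodg$.
The inclusion of this subcategory has an exact left adjoint ${\bf q}$. It
takes an injective resolution of an object of $\Db(kG)$ to the image of that
object in $\stmodg$ \cite{Kr}.

For $f$ of positive degree, $J[f^{-1}]$ is an acyclic complex of injective
modules, because $J$ has cohomology only in degree zero. So $D$ is acyclic,
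and ${\bf q}$ takes $J\to D$ to $k\to Z^0(D)$. If $f$ is a product of some of
the $f_i$ and $M\in\CM_V$, then
\[
\HHH^*\Hom_{kG}(M,J[f^{-1}])=\Ext^*_{kG}(M,k)[\theta(f)^{-1}]=0.
\]
Hence, $\Homul_{kG}(M,Z^0(D))=0$.

The fiber of $J\to D$ is the direct limit, over $r$, of the Koszul complexes
of $f_1^r,\dots,f_s^r$ on $J$. The terms are injective, so the limit is a
homotopy colimit. Each Koszul complex is an injective resolution of an object
of $\Db(kG)$. For each $i$, that object is built from finitely many shifts of
the cone of $\theta(f_i)^r$. So its support lies in $V$, and ${\bf q}$ takes
it into $\CM_V$. As ${\bf q}$ preserves direct sums, the fiber of
$k\to Z^0(D)$ is in the localizing subcategory generated by $\CM_V$. This
identifies $\CF_V$.

Finally, the group on the left of the formula is
$\Homul_{kG}(M,\Omega^{-i}(\CF_V\otimes N))$, and $D\otimes N$ is a complete
resolution of $Z^0(D)\otimes N$.
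\end{proof}

If $s=1$, then $Z^0(D)$ is a finitely generated module over the noetherian
ring $R[f_1^{-1}]_0$, which acts by $kG$-endomorphisms. So all the morphism
groups of $\CC_V$ are finitely generated over $\End_{\CC_V}(k)$, as Carlson
proved for hypersurfaces and finite groups \cite[Section 7]{Cend}. For
$s>1$, higher \v Cech cohomology of finitely generated $R$-modules enters,
and that need not be finitely generated.

\section{Examples} \label{sec:exm}
We first check that the regular sequence in Theorem \ref{thm:regular} cannot
in general be made central. Let $p=2$ and let $G$ be the quaternion group of
order eight. Suppose that $kG$ were Morita equivalent to the quotient of a
noetherian algebra of finite global dimension by a central regular sequence.
Gulliksen's argument \cite{Gul} (see also \cite{NP}) would make
$\Ext^*_{kG}(k,k)$ a finitely generated module over a polynomial ring on
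variables of degree two. Its Poincar\'e series could then have poles only at
$\pm1$. But the series is
\[
\frac{1+2t+2t^2+t^3}{1-t^4}=\frac{1+t+t^2}{(1-t)(1+t^2)}.
\]
In our model only the invariants of $S$ act on cohomology, and they need not
be generated by linear forms. This is how parameters of higher degree arise
from a single equation that is linear in the $y_i$.

Next we identify the cone $\CR_G$ over the singular locus in some small
cases. Let $G=\bG_{a(1)}$, so that $kG=k[u]/(u^p)$. By Theorem
\ref{thm:embed} and Lemma \ref{lem:linear}, $\CR_G$ is a line that is not
contained in $(u^2)$. By Corollary \ref{cor:element}, it is stable under the
automorphisms $u\mapsto\mu u$. Hence, it is $ku$. If $G$ has height one and
$kG=u(\fh)$, then every closed point of $V_G(k)$ comes from a subgroup
$\bG_{a(1)}$. It follows that
\[
\CR_G=\{v\in\fh\ \vert\ v^{[p]}=0\}\subseteq u(\fh).
\]
So the singular locus is the projectivized restricted nullcone.

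For $G=\langle g\rangle$ cyclic of order $p$, the same argument applies with
the automorphisms $g\mapsto g^j$. Each character of the automorphism group
occurs once in $I_G$, and we find that $\CR_G$ is the line spanned by
\[
\sum_{j=1}^{p-1}j^{-1}(g^j-1).
\]

Finally, let $G=\langle g,h\rangle$ be a Klein four group and $p=2$. The cone
$\CR_G$ is an irreducible surface in the three dimensional space $I_G$. It
maps bijectively onto $I_G/I_G^2$, the ambient space of the usual rank
varieties \cite{Crank}. It contains the linearly independent elements $g-1$,
$h-1$ and $gh-1$, so it is not a plane.

\end{document}
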